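\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\hh}{\hat h}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trop}{trop}
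\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{The Lang--Silverman Conjecture in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lang--Silverman lower bound for canonical heights, up to isogeny, for abelian varieties of every dimension over global function fields. The height of a rational point that generates a Zariski dense subgroup is at least a constant times the degree of the conductor, and at least a constant times the least Faltings height in the isogeny class. The constant depends only on the characteristic, the dimension, and the gonality. The isogeny cannot be omitted: the literal analog of the conjecture fails in every dimension $g\ge2$. For ordinary abelian varieties with trivial trace it holds with the Faltings height raised to the power $1/g$, and this exponent is sharp. We also obtain the optimal dependence on the polarization, which strengthens the theorems of Looper--Yap and Gao--Gu in characteristic zero. The proof combines a purely inseparable descent with a local inequality relating an abelian variety to its dual.
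\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Call a point $P$ on a nonzero abelian variety $A$ {\bf non-degenerate} if $\Z P$ is Zariski dense in $A$. Lang \cite{Lang} and Silverman \cite{Sil} conjectured that the canonical height of a non-degenerate rational point is at least a constant times the height of $A$. Looper and Yap recently established this over function fields of characteristic zero. Below, $h(A)$ is the stable Faltings height, and $A$ is {\bf traceless} if it receives no nonzero homomorphism from a constant abelian variety.

\begin{thm}\label{LY}\cite[Theorem 1.2]{LY}
Let $K$ be the function field of a curve of gonality $\gamma$ in characteristic $0$. Let $A/K$ be a traceless abelian variety of dimension $g$, let $L$ be an ample symmetric line bundle on $A$, and let $P\in A(K)$ be non-degenerate. Then $\hh_L(P)\ge c\max\{1,h(A)\}$, where $c>0$ depends only on $g$ and $\gamma$.
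\end{thm}

We determine what happens in characteristic $p$. Write $\ff(A)$ for the degree of the conductor of $A$, and $h_{\min}(A)$ for the least height of an abelian variety that is $K$-isogenous to $A$. In characteristic zero $h_{\min}(A)=h(A)$.

\begin{thm}\label{main-simple}
Let $K$ be a finite extension of $\Fp(t)$, let $A/K$ be an abelian variety of dimension $g$, let $L$ be an ample symmetric line bundle on $A$, and let $P\in A(K)$ be non-degenerate. Then
\[ \hh_L(P)\ge c\max\{1,\ff(A),h_{\min}(A)\}, \]
where $c>0$ depends only on $p$, $g$, and $[K:\Fp(t)]$.
\end{thm}

The general form of this result allows any perfect field of constants and takes the size of $L$ into account. Put $\chi(L)=(L^g)/g!$.

\begin{defn}
We let $\xi(A,L)$ be the minimum of $\chi(L|_B)^{1/\dim B}$ over all nonzero abelian subvarieties $B$ of $A_{\overline K}$.
\end{defn}

Thus $\xi(A,L)\ge1$ for an ample line bundle $L$. If $A$ is simple over $K$, then $\xi(A,L)=\chi(L)^{1/g}$ by Lemma \ref{filtration}.

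\begin{thm}\label{main}
Let $K$ be the function field of a curve of gonality $\gamma$ over a perfect field of characteristic $p\ge0$. Let $A/K$ be a traceless abelian variety of dimension $g$, let $L$ be an ample symmetric line bundle on $A$, and let $P\in A(K)$ be non-degenerate. Put $H=\max\{1,\ff(A),h_{\min}(A)\}$. Then
\[ \hh_L(P)\ge c\,\xi(A,L)\,H\qquad\text{and}\qquad \hh_L(P)\ge c\,\big(\chi(L)H\big)^{1/g}, \]
where $c>0$ depends only on $p$, $g$, and $\gamma$.
\end{thm}

Replacing $L$ by its powers shows that the exponents of $\xi(A,L)$ and $\chi(L)$ cannot be increased. The factor $\chi(L)^{1/g}$ lets us return from $h_{\min}(A)$ to $h(A)$ when $A$ is ordinary.

\begin{thm}\label{ordinary}
In Theorem \ref{main}, suppose that $p>0$ and that $A$ is ordinary. Then
\[ \hh_L(P)\ge c\,\big(\chi(L)\max\{1,h(A)\}\big)^{1/g}, \]
where $c>0$ depends only on $p$, $g$, and $\gamma$.
\end{thm}

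The exponent of $h(A)$ here is best possible, and without ordinarity no positive exponent works. In particular, Theorem \ref{LY} as stated is false in characteristic $p$.

\begin{thm}\label{sharp}
Let $p$ be a prime and let $g\ge2$. In each of the following cases there is a sequence of traceless abelian varieties $A_j/K$ of dimension $g$ with $h(A_j)\to\infty$, carrying ample symmetric line bundles $L_j$ and non-degenerate points $P_j\in A_j(K)$, with the stated properties.
\begin{itemize}
\item[(a)] $K=\Fp(t)$, each $A_j$ is ordinary, $\chi(L_j)=1$, and $\hh_{L_j}(P_j)=O(h(A_j)^{1/g})$.
\item[(b)] $K$ is a suitable finite extension of $\Fp(t)$, and $\hh_{L_j}(P_j)$ is independent of $j$.
\end{itemize}
\end{thm}

For elliptic curves in characteristic zero, the conjecture was proved by Hindry and Silverman \cite{HS}. Gao and Gu \cite{GG} gave a second proof of Theorem \ref{LY}, with explicit constants. In characteristic $p$ they treat $g=1$, with a constant that involves the inseparable degree of the $j$-invariant. Both proofs of Theorem \ref{LY} use Deligne's Arakelov inequality, which fails in characteristic $p$, and the treatment of additive reduction in \cite{GG} requires tame ramification. Neither bound grows with $L$. Over number fields, lower bounds proportional to $\chi(L)^{1/g}$ go back to Bertrand \cite{Ber} (see also \cite{BG}), with constants that depend on $A$.

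Our diophantine argument follows the plan of \cite{GG}. One constructs a section of a high power of $L$ that is small near the rational points at each bad place, deduces that it vanishes to high order at points of small height, and applies a zero estimate. We add two ingredients. First, $A$ can be replaced by a purely inseparable cover that has the same rational points and satisfies an Arakelov inequality. This builds on the work of R\"ossler \cite{R1,R2} and Yuan \cite{Yuan} on isogenies of height one. Second, we estimate the \emph{product} of the contributions of a bad place for $A$ and for $A^\vee$. This product has a lower bound that is independent of the component group and of the shape of the polarization, even when the ramification is wild. Running the argument at the origin of $A^\vee$, in the spirit of Masser's matrix lemma, bounds the total contribution for $A^\vee$ from above. Hence the total contribution for $A$ is large.

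Section \ref{prelim} collects background. The inseparable descent is carried out in Section \ref{descent}, and the local inequality is proved in Section \ref{local}. In Section \ref{line} we combine the two over $k(t)$, and in Section \ref{proofs} we deduce Theorems \ref{main-simple}, \ref{main}, and \ref{ordinary} by restriction of scalars. Section \ref{examples} contains the examples, and Section \ref{applications} gives two applications.

\section{Preliminaries}\label{prelim}

Let $k_0$ be a perfect field of characteristic $p\ge0$ with algebraic closure $k$, and let $K$ be the function field of a smooth projective geometrically connected curve over $k_0$. The gonality $\gamma$ is the least degree of $K$ over a subfield $k_0(t)$. An extension of least degree is separable. Heights are normalized so that the height of $x\in K$ is its degree as a map to $\mathbb P^1$. Heights, degrees of conductors, and tracelessness are unchanged on passing to $Kk$. If $A$ is traceless, then $A(Kk)$ is finitely generated by the Lang--N\'eron theorem. Abelian subvarieties of $A_{\overline K}$ are defined over the separable closure, so the Galois invariant ones are defined over $K$. See \cite{Con} for these facts.

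\subsection{Polarizations}
By a {\bf polarization} we mean an ample class in $\mathrm{NS}(A_{\overline K})\otimes\Q$. It is defined over $K$ if it is Galois invariant, and then some multiple is the class of a very ample symmetric line bundle on $A$. We write $L'\le L$ if $L-L'$ is nef. For nef classes this implies $\chi(L')\le\chi(L)$ and $\hh_{L'}\le\hh_L$.

Fix a polarization $L$. For an abelian subvariety $B$, write $\chi(B)=\chi(L|_B)$, with $\chi(0)=1$. Let $B^\perp$ be the orthogonal complement of $B$, and let $L_{A/B}$ be the class on $A/B$ that pulls back to $L|_{B^\perp}$. It is the largest class whose pullback to $A$ is $\le L$. The isogenies $B\times B^\perp\to A$ and $B^\perp\to A/B$ have the same degree, so $\chi(L)=\chi(B)\chi(L_{A/B})$. The next inequality is well known; compare \cite{GR}.

\begin{lem}\label{modular}
Let $B,B'$ be abelian subvarieties of $A$, let $B''$ be the reduced identity component of $B\cap B'$, and let $n$ be the degree of the isogeny $B'/B''\to(B+B')/B$. Then
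\[ n\,\chi(B+B')\,\chi(B'')\le\chi(B)\,\chi(B'). \]
\end{lem}
\begin{proof}
The pullback of $L_{(B+B')/B}$ is $\le L_{B'/B''}$, by the maximality of the latter. Now apply $\chi$.
\end{proof}

Since $\chi(B+B')/\chi(B)$ is the value of $\chi$ on the restriction of $L_{A/B}$ to $(B+B')/B$, we get
\begin{equation}\label{ext}
\xi(A,L)\ge\min\{\xi(B,L|_B),\ \xi(A/B,L_{A/B})\}\qquad(0\ne B\ne A).
\end{equation}

\begin{lem}\label{filtration}
Let $L$ be a polarization of $A$ defined over $K$, and let $g=\dim A$.
\begin{itemize}
\item[(a)] There are abelian subvarieties $0=B_0\subsetneq\dots\subsetneq B_l=A$ over $K$ such that $\chi(L)=\prod\xi_i^{g_i}$, where $g_i=\dim B_i/B_{i-1}$ and $\xi_i=\xi(A/B_{i-1},L_{A/B_{i-1}})$.
\item[(b)] There is a polarization $L'\le L$ over $K$ with $\xi(A,L')\ge\xi(A,L)/2$ and $\chi(L')\le(2\xi(A,L'))^g$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma \ref{modular}, the subvarieties $B$ with $\chi(B)=\xi(A,L)^{\dim B}$ are closed under sums. The largest one, $B_1$, is therefore defined over $K$. Repeating this on $A/B_1$ gives (a).

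The induced polarization on $B_i/B_{i-1}$ has $\chi=\xi_i^{g_i}$ and $\xi=\xi_i$. Testing the definition of $\xi_i$ on $B_{i+1}/B_{i-1}$ shows that $\xi_{i+1}\ge\xi_i$. Up to isogeny, $A$ is the orthogonal product of the $B_i/B_{i-1}$. Multiply $L$ on the $i$th factor by a rational number $a_i$ with $\xi_1/2\le a_i\xi_i\le\xi_1$, and call the result $L'$. Then $L'\le L$ and $\chi(L')\le\xi_1^g$, while $\xi(A,L')\ge\xi_1/2$ by \eqref{ext}.
\end{proof}

Let $\phi_L:A\to A^\vee$ be the map attached to $L$. A polarization $L^\dagger$ of $A^\vee$ is {\bf $\nu$-dual} to $L$ if $\phi_{L^\dagger}\phi_L=\nu$. In that case $\chi(L)\chi(L^\dagger)=\nu^g$. Let $B\subset A^\vee$ have codimension $e\ge1$, and put $B'=(A^\vee/B)^\vee\subset A$. Then $B^\perp=\phi_L(B')$, so $L^\dagger_{A^\vee/B}$ is $\nu$-dual to $L|_{B'}$. Hence
\begin{equation}\label{dual}
\chi(L^\dagger)/\chi(L^\dagger|_B)=\nu^e/\chi(L|_{B'})\le\big(\nu/\xi(A,L)\big)^e.
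\end{equation}

\subsection{A zero estimate}
The following is a case of Philippon's zero estimate \cite{Phi}. We recall the argument in order to show that it holds in every characteristic.

\begin{lem}\label{zero}
Let $L$ be a very ample symmetric line bundle on an abelian variety $A$ of dimension $g$ over an algebraically closed field. Let $P\in A$, and let $N\ge0$ and $\tau\ge1$ be integers. Suppose that a nonzero $s\in H^0(A,L)$ vanishes to order greater than $g\tau$ at $iP$ for $0\le i\le gN$. Then there is an abelian subvariety $B$ of codimension $e\ge1$ with
\[ n\,\tau^e\chi(L|_B)\le3^gg!\,\chi(L), \]
where $n$ is the number of classes of $0,P,\dots,NP$ modulo $B$.
\end{lem}
\begin{proof}
Let $\cI_a$ be the ideal sheaf generated by the Hasse derivatives of $s$ of order at most $a$. Its zero set is $\{x:\ord_xs>a\}$. The sheaf $\cI_a\otimes L^2$ is generated by global sections, namely the Taylor coefficients of order at most $a$ at $y=0$ of the sections $s(x+y)s'(x-y)$ of $L^2\boxtimes L^2$, for $s'\in H^0(A,L)$.

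Let $Z_j=\{x:\ord_{x+iP}s>j\tau\text{ for }0\le i\le jN\}$. Then $A\ne Z_0\supset\dots\supset Z_g\ni0$, so $\dim Z_j=\dim Z_{j+1}$ for some $j<g$. Let $W$ be a component of $Z_{j+1}$ of this dimension, and let $B$ be the reduced identity component of its stabilizer. The set $\{x:W+x\subset Z_j\}$ is a finite union of cosets of $B$. It is the zero set of the sum $\cI$ of the pullbacks of $\cI_{j\tau}$ under translation by $w+iP$, for $w\in W$ and $0\le i\le jN$. Since $W\subset Z_{j+1}$, the sections of $\cI$ vanish to order greater than $\tau$ along $iP+B$ for $0\le i\le N$.

By the theorem of the square, $\cI\otimes L^3$ is globally generated. So $e$ general sections of it intersect properly, and each of our $n$ cosets occurs in the intersection with multiplicity at least $\tau^e$. Thus $n\tau^e(L^{g-e}\cdot B)\le3^e(L^g)$.
\end{proof}

\subsection{Hodge bundles and conductors}\label{hodge}
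Let $\ell$ be the least odd prime different from $p$. Given $A/K$ of dimension $g$, put $K'=Kk(A[\ell])$ and $d=[K':Kk]\le\ell^{4g^2}$. Then $A$ is semistable over $K'$. Let $C$ be the curve with function field $K'$, let $q$ be its genus, let $S\subset C$ be the set of places of bad reduction of $A_{K'}$, and put $\kappa=2q+|S|$.

Let $\cA\to C$ be the identity component of the N\'eron model, let $\fg(A)$ be its Lie algebra, and let $\omega(A)=\fg(A)^\vee$. Thus $h(A)=\deg\omega(A)/d$. We use the same curve $C$ for all varieties isogenous to $A$. We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder--Narasimhan slopes of a bundle. Recall that there is no nonzero map $\mathcal E\to\mathcal E'$ if $\mu_{\min}(\mathcal E)>\mu_{\max}(\mathcal E')$.

\begin{fact}\label{degree}
We have $\deg\omega(A)=\deg\omega(A^\vee)\ge0$ \cite[IX.2]{MB}. If $p=0$, then $\omega(A)$ is nef \cite{Gri} and $\deg\omega(A)\le g\kappa/2$ \cite{Del}.
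\end{fact}

\begin{fact}\label{GM}
There is a vector bundle $\cH$ on $C$ with generic fiber $H^1_{\rm dR}(A_{K'})$, on which the Gauss--Manin connection has only logarithmic poles along $S$. It contains $\omega(A)$ as a subbundle, and $\cH/\omega(A)$ injects into $\fg(A^\vee)$.
\end{fact}

For principally polarized $A$, this is the pullback of the canonical extension on a toroidal compactification; see \cite[Chapter VI]{FC} or \cite[Proposition 6.9]{Lan}. In general $A$ is a direct factor of $(A\times A^\vee)^4$, which is principally polarized by Zarhin's trick, and one intersects the bundle for that variety with $H^1_{\rm dR}(A_{K'})$.

\begin{fact}\label{frob}\cite[Section 2]{Langer}
If $p>0$, if $\Fr$ is the absolute Frobenius of $C$, and if $\mathcal E$ has rank at most $g$, then
\[ \mu_{\max}(\Fr^*\mathcal E)\le p\mu_{\max}(\mathcal E)+(g-1)\kappa,\qquad \mu_{\min}(\Fr^*\mathcal E)\ge p\mu_{\min}(\mathcal E)-(g-1)\kappa. \]
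\end{fact}

Suppose now that $K=k(t)$. For each place $v$ of $K$ where $A$ has bad reduction, fix a place $w\mid v$ of $K'$ with uniformizer $\pi$. Let $i_v$ be the maximum of $\ord_w(\sigma\pi-\pi)$ over $1\ne\sigma\in\Gal(K'_w/K_v)$, with $i_v=1$ if this group is trivial. The tame part of the conductor at $v$ lies between $1$ and $2g$. The wild part is $\sum_{j\ge1}[G_0:G_j]^{-1}\operatorname{codim}A[\ell]^{G_j}$, where the ramification group $G_j$ is nontrivial exactly when $j<i_v$. Together with Riemann--Hurwitz, this gives
\begin{equation}\label{conductor}
I/d\le\ff(A)\le2gI\quad\text{and}\quad\kappa\le dI,\qquad\text{where } I=\sum_vi_v.
\end{equation}

\subsection{Uniformization}\label{unif}
Let $F=k((\pi))$, with valuation ring $O$ and $|\pi|=\exp(-1)$, and let $\overline O$ be the valuation ring of $\overline F$. Let $A/F$ be semistable. Let $L$ be an ample symmetric line bundle, rigidified at the origin and given its canonical metric. We use the following facts from \cite[Chapters II, III]{FC} and \cite{BL}; for the metric, see also \cite{FRSS}.

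\begin{fact}\label{raynaud}
There is an extension $0\to T\to E\to\cB\to0$ over $O$ of an abelian scheme by a split torus, and a lattice $Y\subset E(F)$, such that $A^{\rm an}=E^{\rm an}/Y$. The formal completions of $E$ and $\cA$ agree. For $F_1/F$ finite, $E(F_1)=T(F_1)+E(O_{F_1})$ maps onto $A(F_1)$. Let $X$ be the character group of $T$. The homomorphism $\trop:E(\overline F)\to X^\vee_\R$ has kernel $E(\overline O)$, maps $E(F)$ onto $X^\vee$, and embeds $Y$ as a lattice. For $A^\vee$, one exchanges $X$ and $Y$, keeps the pairing between them, and replaces $\cB$ by $\cB^\vee$. All of this is functorial.

The map $\phi_L$ induces $\phi:Y\to X$, and $\langle\phi y,y'\rangle$ extends to an inner product on $X^\vee_\R$. The pullback of $L$ to $E^{\rm an}$ comes from an ample line bundle $M$ on $\cB$, the map $\phi_M$ is induced by $\phi_L$, and $\chi(L)=[X:\phi Y]\chi(M)$.
\end{fact}

\begin{fact}\label{fourier}
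A section $s\in H^0(A,L^m)$ has an expansion $s=\sum_{u\in X}a_u\otimes\epsilon_u$ on $E^{\rm an}$. Here $a_u\in H^0(\cB_F,M^m\otimes\mathcal P_u)$ with $\mathcal P_u\in\operatorname{Pic}^0(\cB)$, and $\epsilon_u$ is the tautological trivialization of $\mathcal P_u^{-1}$ on $E$. With $\|a_u\|$ measured in the model metric,
\[ \|(a_u\otimes\epsilon_u)(x)\|=\|a_u(x)\|\exp\big(-\langle u,\trop x\rangle-m\Theta(\trop x)\big), \]
where $\Theta(z)-|z|^2/2$ is linear. Translation by $y\in Y$ permutes the terms isometrically, shifting $u$ by $m\phi(y)$. The terms indexed by representatives of $X/m\phi Y$ may be prescribed freely. The supremum of $\|s\|$ is the largest of the suprema of the terms.
\end{fact}

\section{Inseparable descent}\label{descent}

We keep the notation of Section \ref{hodge}. Our goal is the following theorem.

\begin{thm}\label{reduce}
There is a purely inseparable $K$-isogeny $A_1\to A$, bijective on $K$-points, such that $\mu_{\max}(\omega(A_1))$ and $\mu_{\max}(\omega(A_1^\vee))$ are at most $c(p,g)\kappa$.
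\end{thm}

If $p=0$, we may take $A_1=A$ by Fact \ref{degree}. So assume that $p>0$. An isogeny has {\bf height one} if Frobenius kills its kernel. Such kernels correspond to subspaces of the Lie algebra that are stable under the $p$th power map. For a $K$-isogeny $A'\to A$ of height one, let $\fn\subset\fg(A')$ be the subbundle whose generic fiber is the Lie algebra of the kernel. The next two lemmas are essentially in \cite{R1,R2,Yuan}.

\begin{lem}\label{quotient}
There is an exact sequence $0\to\fg(A')/\fn\to\fg(A)\to\Fr^*\fn\to0$. In particular, $\deg\omega(A)=\deg\omega(A')-(p-1)\deg\fn$.
\end{lem}
\begin{proof}
The subbundle $\fn$ defines a finite flat subgroup $\mathcal N$ of the Frobenius kernel $\cA'[\Fr]$, and $\cA=\cA'/\mathcal N$. Take Lie algebras in the exact sequence $0\to\cA'[\Fr]/\mathcal N\to\cA[\Fr]\to\mathcal N^{(p)}\to0$ of groups of height one.
\end{proof}

\begin{lem}\label{lift}
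If $\mu_{\max}(\Fr^*\fn)<-\kappa$, then $A'(K)\to A(K)$ is bijective.
\end{lem}
\begin{proof}
The Frobenius of $A'$ factors through $A$, so $x\in A(K)$ has a unique preimage $z\in A'(K^{1/p})$. Pull back invariant differentials along $z$, into $\Omega_{K'^{1/p}/K'}$. Identify the cover of $C$ given by $K'^{1/p}$ with $\Fr:C\to C$. Then $z^*$ is a rational section of $\Fr^*\fg(A')\otimes\Omega_C$. It kills the differentials that come from $A$, because $x$ is rational. So it is a rational section of $\Fr^*\fn\otimes\Omega_C$.

The section $z^*$ is additive in $z$. At each place, $z$ is the sum of an integral point of $\cA'$ and a point of the torus in Fact \ref{raynaud}. The first contributes no pole, and the second contributes an integral combination of logarithmic differentials. Hence $z^*$ is a global section of $\Fr^*\fn\otimes\Omega_C(S)$, and it vanishes by the hypothesis. The coordinates of $z$ thus have zero differential, so they lie in $K'\cap K^{1/p}=K$.
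\end{proof}

\begin{lem}\label{horizontal}
Let $W\subset H^0(A,\Omega^1_{A/K})$ be stable under the Gauss--Manin connection. Suppose that its annihilator $\fh\subset\Lie A$ is the Lie algebra of a subgroup $H$ of height one. Then there is a $K$-isogeny $A'\to A$ of height one such that $\Lie A'$ has image $\fh$.
\end{lem}
\begin{proof}
Let $D=d/dt$ for a separating element $t\in K$, so that $D^p=0$ and $\ker D=K^p$. Lift $D$ to derivations $D_i$ on an open cover of $A$. For $\alpha\in W$, the class $\nabla_D\alpha$ is represented, up to a sign convention, by the \v Cech--de Rham cocycle $(\mathcal L_{D_i}\alpha,\langle\alpha,D_i-D_j\rangle)$, where $\mathcal L$ is the Lie derivative. Its image in $H^1(A,\cO_A)$ is zero. We may therefore change the $D_i$ so that $D_i-D_j\in\cO_A\otimes\fh$. Then $\mathcal L_{D_i}\alpha=\nabla_D\alpha\in W$. For $\partial\in\fh$, applying $D_i$ to $\langle\alpha,\partial\rangle=0$ gives $\langle\alpha,[D_i,\partial]\rangle=0$. So $[D_i,\fh]\subset\cO_A\otimes\fh$.

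The structure sheaf of $A/H$ is the subsheaf $\cR\subset\cO_A$ killed by $\fh$. The $D_i$ therefore preserve $\cR$ and induce a single derivation $\overline D$ of it. After adding one invariant vector field to all the $D_i$, we may assume that $\overline D$ preserves the ideal of the origin. Now $\overline D^{\,p}$ is a vector field on $A/H$ that vanishes at the origin, so it is zero.

By Cartier descent, $\cR=\cR_0\otimes_{K^p}K$, where $\cR_0=\ker\overline D$, and the origin descends as well. Hence $\cR_0$ is the structure sheaf of an abelian variety over $K^p$, and $\cR_0^{1/p}$ is that of an abelian variety $A'$ over $K$. The inclusions $\cR\subset\cO_A\subset\cR_0^{1/p}$ give isogenies $A'\to A\to A/H$ whose composite is the Frobenius of $A'$. Thus $A'[\Fr]$ maps onto $H$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduce}]
Among the purely inseparable $K$-isogenies $A_1\to A$ that are bijective on $K$-points, choose one that minimizes the nonnegative integer $\deg\omega(A_1)$, and rename $A_1$ as $A$. By Lemmas \ref{quotient} and \ref{lift},
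\begin{equation}\label{minimal}
\text{no nontrivial $K$-isogeny $A'\to A$ of height one has $\mu_{\max}(\Fr^*\fn)<-\kappa$.}
\end{equation}
Harder--Narasimhan filtrations are stable under $\Gal(K'/K)$, so all subspaces used below are defined over $K$.

We first claim that $\mu:=\mu_{\max}(\fg(A^\vee))\le g\kappa$. Suppose not, and let $\fh$ be the first step of the filtration of $\fg(A^\vee)$, say of rank $r$. By Fact \ref{frob}, $\mu_{\min}(\Fr^*\fh)>\mu$, so the $p$th power map $\Fr^*\fh\to\fg(A^\vee)$ is zero. Thus $\fh$ defines a subgroup $H\cong\alpha_p^r$ of $A^\vee$. The dual isogeny $A'=(A^\vee/H)^\vee\to A$ also has kernel $\alpha_p^r$. Applying Lemma \ref{quotient} to both isogenies and using Fact \ref{degree}, we see that its bundle $\fn$ has degree $-r\mu$.

Let $\fn/\fn'$ be the last Harder--Narasimhan quotient of $\fn$. It is semistable of slope at most $-\mu$. The $p$th power map vanishes on $\fn$, so $\fn'$ defines a subgroup of $A'$, with quotient $A''$. By Lemma \ref{quotient}, the bundle attached to $A''\to A$ is $\fn/\fn'$. But $\mu_{\max}(\Fr^*(\fn/\fn'))\le-p\mu+(g-1)\kappa<-\kappa$, contrary to \eqref{minimal}.

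Next put $a_i=g(2p^i-1)\kappa$, so that $a_0=g\kappa$ and $a_{i+1}\ge pa_i+g\kappa$. We claim that $\mu_{\max}(\omega(A))\le a_g$. If not, then one of the $g$ intervals $(a_i,a_{i+1}]$ with $0\le i<g$ contains no slope of $\omega(A)$. So some nonzero step $W$ of its filtration has all slopes greater than $a_{i+1}$, while $\omega(A)/W$ has all slopes at most $a_i$. By Fact \ref{GM} and the first claim, $\mu_{\max}(\cH/W)\le a_i$. The $\cO_C$-linear map $W\to(\cH/W)\otimes\Omega_C(S)$ induced by the connection is therefore zero. That is, $W$ is stable under the connection.

Let $\fh\subset\fg(A)$ be the annihilator of $W$. All slopes of $\Fr^*\fh$ are at least $-pa_i-g\kappa\ge-a_{i+1}$, and $\mu_{\max}(\fg(A)/\fh)<-a_{i+1}$. So $\fh$ is stable under the $p$th power map. Lemmas \ref{horizontal} and \ref{quotient} now give an isogeny $A'\to A$ of height one with $\Fr^*\fn\cong\fg(A)/\fh$. This again contradicts \eqref{minimal}.

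Finally, $\omega(A^\vee)$ has degree at most $ga_g$ and all its slopes are at least $-g\kappa$. Hence $\mu_{\max}(\omega(A^\vee))\le ga_g+g^2\kappa$.
\end{proof}

\section{A local inequality for dual abelian varieties}\label{local}

In the setting of Section \ref{unif}, put $V_m=H^0(A,L^m)$. For a Zariski dense set $\Omega\subset A(\overline F)$, let $\|s\|_\Omega=\sup_{x\in\Omega}\|s(x)\|$, and let $\Lambda_m(\Omega)\subset V_m$ be the lattice where $\|s\|_\Omega\le1$. Put $\Lambda_m=\Lambda_m(A(\overline F))$ and
\[ \delta(\Omega,L)=\liminf_{m\to\infty}\frac{\length(\Lambda_m(\Omega)/\Lambda_m)}{m\dim V_m}. \]
This can only increase when $\Omega$ shrinks. Let $U_i(A)\subset\cA(\overline O)$ be the kernel of reduction modulo $\pi^i$, with $U_0(A)=\cA(\overline O)$. Throughout this section, $L^\dagger$ is an ample symmetric line bundle on $A^\vee$ that is $\nu$-dual to $L$.

\begin{prop}\label{product}
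Let $A$, $L$, $L^\dagger$ be defined over $K=k(t)$. Let $v$ be a place of bad reduction, and let $F=K'_w$, $d$, and $i_v$ be as in Section \ref{hodge}. Then
\[ \delta\big(dA(K)+U_{i_v}(A),L\big)\cdot\delta\big(U_{i_v}(A^\vee),L^\dagger\big)\ge c(g)\,\nu\,i_v^2 \]
for some $c(g)>0$.
\end{prop}

We deduce this from two lemmas. The first deals with toric reduction.

\begin{lem}\label{toric}
If $T\ne0$, then $\delta(A(F)+U_0(A),L)\cdot\delta(U_0(A^\vee),L^\dagger)\ge2^{-12}\nu$.
\end{lem}
\begin{proof}
Let $r=\dim T$, and use the inner product to regard $X$ as a lattice in $X^\vee_\R$. Suppose that $\Omega$ tropicalizes into $Y'/Y$ for a lattice $Y'\supset Y$. The exponential factor in Fact \ref{fourier} is largest at a point $z_u=z_0-u/m$. Its value at $z$ is $\exp(-m|z-z_u|^2/2)$ times its maximum. The space $V_m$ is an orthogonal sum of subspaces of equal dimension indexed by $u\in X/m\phi Y$, and on the subspace with index $u$ we have
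\[ \|s\|_\Omega\le\|s\|_{A(\overline F)}\exp\big(-m\operatorname{dist}(z_u,Y')^2/2\big). \]
The $z_u$ equidistribute in $X^\vee_\R/Y$ as $m\to\infty$. So $\delta(\Omega,L)$ is at least the mean of $\operatorname{dist}(z,Y')^2/2$. The distance is at least $\covol(Y')^{1/r}/4$ on at least half of the torus, so
\[ \delta(\Omega,L)\ge2^{-6}\covol(Y')^{2/r}. \]

For $A$ we take $Y'=X^\vee$. For $A^\vee$ we take $Y'$ to be the period lattice $X$, on which $L^\dagger$ induces $\nu$ times our inner product. The lattices $X$ and $X^\vee$ are dual, so their covolumes for our inner product are reciprocal. The lemma follows.
\end{proof}

The second lemma deals with ramification. Counting sections along infinitesimal neighborhoods in the special fiber was used in \cite{GG} for tame, potentially good reduction.

\begin{lem}\label{ramified}
Let $\sigma$ be a $k$-automorphism of $F$ of order $n$, and let $i=\ord(\sigma\pi-\pi)$. Suppose that $A$, $L$, $L^\dagger$ are defined over $F^\sigma$ and that $\sigma$ acts nontrivially on the special fiber $E_k$. Then
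\[ \delta\big(nA(F^\sigma)+U_i(A),L\big)\cdot\delta\big(nA^\vee(F^\sigma)+U_i(A^\vee),L^\dagger\big)\ge\frac{\nu\,i^2}{16\,n^{12g}}. \]
\end{lem}
\begin{proof}
The automorphism $\sigma$ acts on all the data of Fact \ref{raynaud}. Write $\Tr=1+\sigma+\dots+\sigma^{n-1}$. Let $T_0\subset T$ be the subtorus with cocharacter group $(X^\vee)^\sigma$, let $X_0$ be its character group, and put $E'=E/T_0$. Put
\[ B=\Tr(\cB_k),\qquad b=\dim B,\qquad r_0=\dim T_0,\qquad e=g-b-r_0, \]
and $\chi_0=[X_0:\phi Y^\sigma]\,\chi(M|_B)$. If $e=0$, then $\sigma-1$ would induce a nonzero homomorphism $\cB_k\to T_k$, which is impossible. So $e\ge1$.

\emph{The fixed scheme.} Let $J$ be the ideal of the fixed scheme of $\sigma$ on $E'$, locally generated by the functions $\sigma f-f$. It contains $\pi^i$, and modulo $\pi$ it defines $G=\ker(\sigma-1)\subset E'_k$. Let $B'=\Tr(E'_k)\subset G$. The map $\Tr$ is multiplication by $n$ on $G$ and is zero on $T/T_0$. Hence $B'\to B$ is an isogeny with kernel killed by $n$, and $B'$ is an abelian variety. Moreover $nG=B'$, so $G=B'+G[n]$ and $G/B'$ has order at most $n^{2g}$.

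We claim that for $j\ge1$ and $u\in X$,
\begin{equation}\label{count}
\length H^0\big(E',(\cO/J^j)\otimes M^m\otimes\mathcal P_u\big)\le i\,n^{4g}j^{e+1}m^b\chi(M|_B).
\end{equation}
The image of $\sigma-1$ is smooth of dimension $e$, so $G$ is locally cut out in $E'_k$ by $e$ elements $f_1,\dots,f_e$ of $J$. The local ring of $E'$ at a generic point of $G$ is regular of dimension $e+1$. In it, $J$ contains the parameter ideal $(\pi^i,f_1,\dots,f_e)$, whose colength is $i$ times the multiplicity of $G$. So the lengths of $\cO/J^j$ at the generic points of $G$ add up to at most $i\,n^{2g}\binom{j+e}{e+1}\le i\,n^{2g}j^{e+1}$.

Now filter $\cO/J^j$ by the powers of the ideal of $G_{\rm red}$. Each point of $B'(k)$ lifts to a point of $\Tr E'(O)$, and translation by such a point preserves $J$. The graded pieces are therefore translation invariant sheaves on cosets of $B'$. Such a sheaf is a successive extension of algebraically trivial line bundles \cite[Theorem 4.17]{Muk}. Each of these contributes $m^b\chi(M|_{B'})\le n^{2g}m^b\chi(M|_B)$ to the length. This proves \eqref{count}.

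\emph{Small sections.} Let $\Omega'\subset E'(\overline O)$ be the group of points congruent modulo $\pi^i$ to a point of $E'(O)^\sigma$. Local sections of $J$ have absolute value at most $|\pi|^i$ on $\Omega'$. Let $\widetilde\Omega\subset E(\overline F)$ be the inverse image of $\Omega'$. Since $T/T_0$ has no nonzero invariant cocharacter, $E'(F)^\sigma=E'(O)^\sigma$. So $\widetilde\Omega$ contains $E(F)^\sigma$, and in particular $Y^\sigma$ and $\Tr E(F)$. Its image in $A(\overline F)$ thus contains $\Omega:=nA(F^\sigma)+U_i(A)$.

For $s\in V_m$ and $\eta\in X_0$, let $s_\eta$ be the sum of the Fourier terms whose index restricts to $\eta$. Fix one such index $u$. Then $s_\eta=a_\eta\otimes\epsilon_u$, where $a_\eta$ is an analytic section of $M^m\otimes\mathcal P_u$ on $E'$. If $x\in E(\overline F)$ has image $x'\in E'(\overline O)$, then $\trop x\in(X^\vee_\R)^\sigma$ and
\[ \|s_\eta(x)\|=\|a_\eta(x')\|\exp\big(-\langle\eta,\trop x\rangle-m\Theta(\trop x)\big). \]
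Let $\rho_\eta$ be the maximum of the exponential factor on $(X^\vee_\R)^\sigma$. The supremum of $\|s_\eta\|$ on the fiber over $x'$ is then $\rho_\eta\|a_\eta(x')\|$. Choose $c_\eta\in F$ with $|\pi|\rho_\eta<|c_\eta|\le\rho_\eta$. For $s\in\Lambda_m$, the section $c_\eta a_\eta$ has norm at most $1$ on $E'(\overline O)$. It is thus a section on the formal completion of the smooth scheme $E'$.

Let $\Lambda'\subset\Lambda_m$ be defined by the conditions $c_\eta a_\eta\equiv0\pmod{J^j}$, where $\eta$ runs over representatives of $X_0/m\phi Y^\sigma$. By \eqref{count},
\[ \length(\Lambda_m/\Lambda')\le i\,n^{4g}j^{e+1}m^{g-e}\chi_0. \]
The supremum of $\|s_\eta\|$ on $\widetilde\Omega$ depends only on the class of $\eta$, because $\widetilde\Omega$ is stable under $Y^\sigma$. Hence $\|s\|_\Omega\le|\pi|^{ij-1}$ for all $s\in\Lambda'$.

Take $j=\lfloor m\theta\rfloor$, where $\theta=\big(\chi(L)/(2n^{4g}\chi_0)\big)^{1/e}$. Since $\dim V_m=m^g\chi(L)$, the length of $\Lambda_m/\Lambda'$ is at most $ij\dim V_m/2$. As $\pi^{1-ij}\Lambda'\subset\Lambda_m(\Omega)$, we conclude that
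\begin{equation}\label{gain}
\delta(\Omega,L)\ge i\theta/2.
\end{equation}

\emph{Duality.} Mark the corresponding objects for $(A^\vee,L^\dagger)$ with a dagger. The maps induced by $\phi_L$ and $\phi_{L^\dagger}$ commute with $\sigma$, so $b$, $r_0$, and $e$ are unchanged. The injection $X^\sigma\to X_0$ has cokernel killed by $n$, and the composite of $\phi:Y^\sigma\to X^\sigma$ and $\phi^\dagger:X^\sigma\to Y^\sigma$ is $\nu$. So the product of the lattice indices in $\chi_0$ and $\chi_0^\dagger$ is at most $n^{2g}\nu^{r_0}$.

Next, $\chi(M|_B)^2$ is the degree of the composite of $\phi_M:B\to B^\dagger$ and the restriction map $B^\dagger\to B^\vee$. The kernel of the second map is killed by $n$, since $\Tr$ on $\cB_k^\vee$ factors through $B^\vee$ and equals $n$ on $B^\dagger$. The same holds with the roles exchanged, and $\phi_{M^\dagger}\phi_M=\nu$. Hence $\chi(M|_B)\chi(M^\dagger|_{B^\dagger})\le n^{2g}\nu^b$.

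Altogether $\chi_0\chi_0^\dagger\le n^{4g}\nu^{g-e}$. Since $\chi(L)\chi(L^\dagger)=\nu^g$, we get $\theta\theta^\dagger\ge\nu/(4n^{12g})$. Now multiply \eqref{gain} by its dual.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
If $i_v=1$ and $T\ne0$, use Lemma \ref{toric}. Otherwise $\Gal(F/K_v)\ne1$, because $v$ is a bad place. Choose $\sigma\ne1$ in this group with $\ord(\sigma\pi-\pi)=i_v$. It acts nontrivially on $A[\ell]$, which has a filtration with quotients $T_k[\ell]$, $\cB_k[\ell]$, and $Y/\ell Y$.

Suppose that $\sigma$ acts trivially on $E_k$. Then it acts trivially on $X$, hence on $Y$, hence on all three quotients. This forces $T\ne0$, so $i_v>1$, and it forces the order of $\sigma$ to be a power of $\ell$. But $i_v>1$ means that the order of $\sigma$ is a power of $p$, a contradiction. So Lemma \ref{ramified} applies, and the proposition follows because $n$ divides $d$.
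\end{proof}

\section{Small points over $k(t)$}\label{line}

In this section $K=k(t)$, and implied constants depend only on $p$ and $g=\dim A$.

\begin{prop}\label{dichotomy}
There are $c_1,c_2>0$, depending only on $p$ and $g$, with the following property. Let $A/K$ have $\ff(A)>0$, let $L$ be a polarization over $K$, and let $P\in A(K)$ satisfy
\[ \hh_L(P)<c_1\,\xi(A,L)\,\ff(A). \]
Then for some $1\le n\le c_2$, the point $nP$ lies in a proper abelian subvariety defined over $K$.
\end{prop}

We first construct the auxiliary section. The evaluation of its leading term is as in \cite{GG}, and the basis in the first paragraph of the proof is modeled on Looper's \cite{Loo}.

\begin{lem}\label{aux}
Let $A$ be semistable over $K'=k(C)$, where $C$ has genus $q$, and let $L$ be very ample and symmetric. For $w$ in a finite set of places of $K'$, let $i_w\ge1$, and let $\Omega_w$ be a subgroup of $A(\overline{K'_w})$ containing $U_{i_w}(A)$. Let $\Gamma<\sum_w\delta(\Omega_w,L)$. Then for all large $m$ there is a nonzero $s\in H^0(A_{K'},L^m)$ such that
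\[ \Big(\mu_{\max}(\omega(A))+2q+\sum_wi_w\Big)\ord_Qs\ \ge\ m\big(\Gamma-\hh_L(Q)\big) \]
for every $Q\in A(K')$ that lies in all the $\Omega_w$. Here the height is taken relative to $K'$.
\end{lem}
\begin{proof}
The lattices $\Lambda_m$ at the places of $K'$ make $V_m=H^0(A_{K'},L^m)$ into a vector bundle on $C$. We claim that its slope is at least $-O(\log m)$, with a constant depending on $A$ and $L$. The subspace $[2^j]^*V_1\subset V_{4^j}$ has no base points. By the Koszul complex and the vanishing of the higher cohomology of ample line bundles on $A$, the map $[2^j]^*V_1\otimes V_{m-4^j}\to V_m$ is onto if $m>(g+1)4^j$. Take $j$ as large as possible and iterate. We find that $V_m$ has a basis of products of $O(\log m)$ factors, each a pullback under some $[2^j]$ of a member of a fixed finite set of sections. These pullbacks preserve supremum norms, and the claim follows.

Now replace $\Lambda_m$ by $\Lambda_m(\Omega_w)$ at the chosen places. For large $m$ the new bundle has slope at least $m\Gamma+q+1$. By Riemann--Roch it has an invertible subsheaf of degree at least $m\Gamma$. So there is a nonzero $s\in V_m$ with
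\[ \sum_w\log\|s\|_w\le-m\Gamma, \]
where $\|s\|_w$ is the supremum on $\Omega_w$ at the chosen places and on all of $A$ at the others.

Let $\tau=\ord_Qs$, and let $s_Q\in\operatorname{Sym}^\tau\omega(A)\otimes L^m_Q$ be the leading term of $s$ at $Q$. On $Q+U_0(A)$ the canonical metric is a constant multiple of a model metric. Cauchy's inequality on the polydisc $Q+U_{i_w}(A)$ gives $\log\|s_Q\|_w\le\log\|s\|_w+\tau i_w$ at the chosen places. At the others, the open unit polydisc gives $\log\|s_Q\|_w\le\log\|s\|_w$.

If $\mathcal M$ is a line bundle of degree $\lfloor\mu_{\max}(\omega(A))\rfloor+2q$, then $\omega(A)^\vee\otimes\mathcal M$ is globally generated. So $\omega(A)$ embeds in a sum of copies of $\mathcal M$, and an invertible subsheaf of $\operatorname{Sym}^\tau\omega(A)$ has degree at most $\tau\deg\mathcal M$. The metrized line $L_Q$ has degree $\hh_L(Q)$. Therefore
\[ -\tau\deg\mathcal M-m\hh_L(Q)\le\sum_w\log\|s_Q\|_w\le-m\Gamma+\tau\sum_wi_w.\qedhere \]
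\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
Pull $L$ and $P$ back to the variety $A_1$ of Theorem \ref{reduce}. This preserves $\hh_L(P)$, $\ff(A)$, and $K'$, and it does not decrease $\xi(A,L)$. So we may assume that $A=A_1$. Write $\ff=\ff(A)$. By \eqref{conductor}, we have $I\ll\ff\ll I$ and
\[ \mu_{\max}(\omega(A))+\mu_{\max}(\omega(A^\vee))+2q+I\ll\ff. \]
By Lemma \ref{filtration}(b), we may also assume that $\chi(L)\le(2\xi)^g$, where $\xi=\xi(A,L)$. After scaling, $L$ is a very ample symmetric line bundle. Choose $\nu$ so that the $\nu$-dual class is that of a very ample symmetric line bundle $L^\dagger$. Let $\delta_v$ and $\delta_v^\dagger$ be the two factors in Proposition \ref{product}.

First apply Lemma \ref{aux} to $A^\vee$, with $Q=0$ and any $0<\Gamma<\sum\delta_v^\dagger$. For large $m$ we get a section of $(L^\dagger)^m$ that vanishes at the origin to order greater than $g\tau$, for an integer $\tau\gg m\Gamma/\ff$. Lemma \ref{zero} with $P=0$, together with \eqref{dual}, gives $\tau\ll m\nu/\xi$. Hence $\sum\delta_v^\dagger\ll\nu\ff/\xi$. By Cauchy--Schwarz and Proposition \ref{product},
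\[ \Big(\sum_v\delta_v\Big)\Big(\sum_v\delta_v^\dagger\Big)\gg\nu I^2,\qquad\text{so}\qquad\sum_v\delta_v\gg\xi\ff. \]

We may thus apply Lemma \ref{aux} to $A$ with $\Gamma=c_3\xi\ff$, where $c_3=c_3(p,g)>0$. Put $Q=dP$, and let $N$ be an integer to be fixed shortly. If $c_1$ is small enough in terms of $p$, $g$, and $N$, then the points $iQ$ with $0\le i\le gN$ have height at most $\Gamma/2$ relative to $K'$. Our section then vanishes at all of them to order greater than $g\tau$, with $\tau\gg m\xi$.

For an abelian subvariety $B$, put $\Delta(B)=\chi(B)/\xi^{\dim B}\ge1$. Apply Lemma \ref{zero} to $L^m$, and recall that $\chi(L)\le(2\xi)^g$. We obtain a proper abelian subvariety $B$ of $A_{\overline K}$ with $n'\Delta(B)\le c_4$, where $n'$ counts the classes of $0,Q,\dots,NQ$ modulo $B$. The constant $c_4=c_4(p,g)$ does not depend on $N$, so we may take $N=\lceil c_4\rceil$. Then two of these points are congruent modulo $B$. Thus $aQ\in B$ for some $1\le a\le N$, and $\Delta(B)\le c_4$.

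If $B$ is not defined over $K$, choose a conjugate $B'\ne B$. It contains $aQ$, and $\Delta(B')=\Delta(B)$. With $B''$ and $n$ as in Lemma \ref{modular}, we have $naQ\in B''$ and $n\Delta(B'')\le\Delta(B)^2$. Also $\dim B''<\dim B$. After fewer than $g$ such steps we reach a subvariety defined over $K$ that contains a bounded multiple of $P$.
\end{proof}

For $P\in A(K)$, let $B(P)$ be the identity component of the Zariski closure of $\Z P$. It is an abelian subvariety over $K$, and $B(nP)=B(P)$ for $n\ge1$.

\begin{cor}\label{induct}
Let $A/K$ be an abelian variety, let $L$ be a polarization over $K$, and let $P\in A(K)$.
\begin{itemize}
\item[(a)] We have $\hh_L(P)\gg\xi(A,L)\,\ff(B(P))$.
\item[(b)] If $A\ne0$ is traceless, then $\ff(A)\ge1$. If moreover $P$ is torsion, then its order is $\ll1$.
\end{itemize}
\end{cor}
\begin{proof}
For (a), we may assume that $\ff(B(P))>0$. Conductors are isogeny invariant and additive, so $\ff(A)\ge\ff(B(P))$. If the hypothesis of Proposition \ref{dichotomy} fails, we are done. Otherwise a bounded multiple of $P$ lies in a proper subvariety $B$ over $K$. Since $\xi(B,L|_B)\ge\xi(A,L)$, we conclude by induction on $g$.

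If $\ff(A)=0$, then all $\ell$-power torsion is rational, because $\mathbb P^1_k$ is simply connected. For traceless $A\ne0$ this contradicts the Lang--N\'eron theorem. So Proposition \ref{dichotomy} applies to every torsion point of such an $A$, and (b) also follows by induction.
\end{proof}

\section{Proof of Theorems \ref{main-simple}, \ref{main}, and \ref{ordinary}}\label{proofs}

Fix a subfield $K_0=k_0(t)$ over which $K$ is separable of degree $\gamma$. From now on, implied constants depend only on $p$, $g$, and $\gamma$. Let $R$ be the restriction of scalars of $A$ to $K_0$. It is an abelian variety of dimension $g\gamma$ with $R(K_0)=A(K)$, and by adjunction it is traceless if $A$ is. For $P\in A(K)$, let $\ff(A,P)$ be the degree of the conductor over $K_0$ of the subvariety $B(P)\subset R$. This number does not change when $P$ is replaced by a nonzero multiple, or by its image under a $K$-isogeny.

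\begin{lem}\label{weil}
Let $P\in A(K)$ be non-degenerate.
\begin{itemize}
\item[(a)] For every polarization $L$ over $K$, we have $\hh_L(P)\gg\xi(A,L)\,\ff(A,P)$.
\item[(b)] We have $\ff(A)\ll\ff(A,P)$, and there is a $K$-isogeny $\psi:A_1\to A$ with $h(A_1)\ll\ff(A,P)$.
\item[(c)] If $A$ is traceless, then $\ff(A,P)\ge1$, and $\psi$ can be chosen so that $nP\in\psi(A_1(K))$ for some $1\le n\ll1$.
\end{itemize}
\end{lem}
\begin{proof}
Geometrically, $R$ is the product of the conjugates of $A$. The product polarization $L_R$ is defined over $K_0$, and $\xi(R,L_R)\ge\xi(A,L)$ by \eqref{ext}. The height of $P$ for $L_R$ relative to $K_0$ is $\hh_L(P)$. So (a) follows from Corollary \ref{induct}(a).

Put $B=B(P)\subset R$. The image of the natural map $B_K\to A$ contains a nonzero multiple of $P$, so this map is surjective. A separable extension of degree $\gamma$ multiplies the degree of a conductor by at most $\gamma$. Hence $\ff(A)\le\gamma\ff(A,P)$.

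Let $B_1\to B$ be given by Theorem \ref{reduce} over $K_0$. Then $\mu_{\max}(\omega(B_1))\ll\ff(A,P)$ by \eqref{conductor}. Let $A_1$ be the quotient of $(B_1)_K$ by the largest abelian subvariety in the kernel of $(B_1)_K\to A$, and let $\psi:A_1\to A$ be the induced isogeny. The map $(B_1)_K\to A_1$ is smooth. So over a common separable extension, $\omega(A_1)$ injects into the pullback of $\omega(B_1)$. Separable pullback multiplies $\mu_{\max}$ by the degree, and (b) follows.

If $A$ is traceless, then so are $B\ne0$ and $R/B$. By Corollary \ref{induct}(b), we have $\ff(B)\ge1$, and the image of $P$ in $R/B$ has order $n\ll1$. Then $nP\in B(K_0)$ lifts to $B_1(K_0)$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-simple}]
Take $k_0$ to be the field of constants of $K$, so that $\gamma\le[K:\Fp(t)]$. If $\ff(A,P)\ge1$, use Lemma \ref{weil}(a) and (b). Otherwise $\ff(A)=h_{\min}(A)=0$ by (b). Then $A$ has good reduction everywhere, so $\hh_L(P)$ is the degree of a line bundle on the base curve. This integer is positive, because $P$ has infinite order and $K$ is a global field.
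\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{weil} gives $H\ll\ff(A,P)$ and the first inequality. For the second, take the filtration of Lemma \ref{filtration}(a). Each $A/B_{i-1}$ is traceless. The image of $P$ in it is non-degenerate and has height at most $\hh_L(P)$. So Lemma \ref{weil} gives $\hh_L(P)\gg\xi_i$ for all $i$, and $\hh_L(P)\gg\xi_1\ff(A,P)$. Multiplying these bounds with exponents $g_i$, we obtain
\begin{equation}\label{volume}
\hh_L(P)^g\gg\chi(L)\,\ff(A,P),
\end{equation}
which completes the proof.
\end{proof}

For Theorem \ref{ordinary} we need to know how the height varies in an ordinary isogeny class; see \cite{GLP} for a general study of this question.

\begin{lem}\label{variation}
If $\psi:A'\to A$ is an isogeny of ordinary abelian varieties, then $h(A)\le\deg\psi\cdot h(A')$.
\end{lem}
\begin{proof}
For an ordinary variety, the $p$th power map $\Fr^*\fg\to\fg$ is injective. So $p\mu_{\max}(\fg)\le\mu_{\max}(\fg)$, and every subbundle of $\fg$ has degree at most $0$ (compare \cite{R1}).

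After a finite extension of $K$, we may assume that $\psi$ has prime degree. If the degree is not $p$, then $\psi$ identifies the Hodge bundles. If the kernel is $\mu_p$, then $\fg(A')/\fn$ is a subbundle of $\fg(A)$, so $0\le-\deg\fn\le\deg\omega(A')$. Lemma \ref{quotient} then gives $h(A')\le h(A)\le p\,h(A')$. If the kernel is $\Z/p\Z$, then the previous case applied to $\psi^\vee$ gives $h(A)\le h(A')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ordinary}]
Take $\psi:A_1\to A$ and $n$ from Lemma \ref{weil}(c), and write $nP=\psi(P_1)$. The point $P_1$ is non-degenerate, and $\ff(A_1,P_1)=\ff(A,P)\gg\max\{1,h(A_1)\}$. Applying \eqref{volume} to $(A_1,\psi^*L,P_1)$ and then Lemma \ref{variation}, we get
\[ n^{2g}\hh_L(P)^g\gg\chi(L)\deg\psi\cdot\max\{1,h(A_1)\}\ge\chi(L)\max\{1,h(A)\}.\qedhere \]
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{examples}

\begin{proof}[Proof of (a)]
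By \cite{Ulm}, there is a non-isotrivial elliptic curve $E$ over $\Fp(t)$ with $g$ independent rational points. It is ordinary and traceless, with $h(E)>0$ and geometric endomorphism ring $\Z$. So the $g$ points form a non-degenerate point $P\in E^g(K)$. Line bundles on $E^g$ correspond, up to algebraic equivalence, to symmetric integer matrices, and $\chi$ corresponds to the determinant.

Let $J$ be the nilpotent Jordan block of size $g$. For $j\ge1$ put
\[ Q_j=(p^j+J)^{\mathsf T}(p^j+J),\qquad n=2gj. \]
This matrix is positive definite, with determinant $p^n$ and entries $O(p^{2j})$. So the height of $P$ for $Q_j$ is $O(p^{2j})$. Modulo $p$ the matrix has rank $g-1$, so its cokernel is cyclic of order $p^n$. Hence there is a primitive vector $u$ with $Q_ju\equiv0\pmod{p^n}$. In a basis of $\Z^g$ that begins with $u$, the form $Q_j$ has the shape
\[ \begin{pmatrix}p^na&p^nb^{\mathsf T}\\ p^nb&D\end{pmatrix} \]
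with $a$, $b$, $D$ integral.

In these coordinates, let $\psi=(\Fr^n,\mathrm{id}):E^g\to A_j:=E^{(p^n)}\times E^{g-1}$, and let $V^n$ be the isogeny dual to $\Fr^n$. The symmetric endomorphism
\[ \begin{pmatrix}a&b^{\mathsf T}\Fr^n\\ bV^n&D\end{pmatrix} \]
of $A_j$ is the class of a symmetric line bundle $L_j$ over $K$, and $\psi^*L_j$ has class $Q_j$. So $L_j$ is ample, and $\chi(L_j)=\det Q_j/\deg\psi=1$. The point $P_j=\psi(P)$ has height $O(p^{2j})$, whereas $h(A_j)=(p^{2gj}+g-1)h(E)$.
\end{proof}

\begin{proof}[Proof of (b)]
We twist Moret-Bailly's family of supersingular abelian varieties. Let $E_0$ be a supersingular elliptic curve over $\overline{\mathbb F}_p$. Let $C\subset E_0^g$ be the inverse image of a general complete intersection curve in $E_0^g/\{\pm1\}$. It is smooth and irreducible, and it lies in no translate of a proper abelian subvariety. Take a finite field $k_0$ over which $E_0$ and $C$ are defined. Let $K=k_0(C/\{\pm1\})$, and let $E/K$ be the quadratic twist of $E_0$ by $k_0(C)$. Then $E$ is traceless, and the inclusion of $C$ defines a non-degenerate point $P\in E^g(K)$.

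Fix a nonconstant $x\in K$. The $p$th power map on $\Lie E^g$ is zero, so the line $(1:x^j:0:\dots:0)$ defines a subgroup of height one. Let $A_j$ be the quotient. By Lemma \ref{quotient}, $h(A_j)=(p-1)j\deg x$. The Frobenius map $E^g\to(E^g)^{(p)}$ factors through $A_j$. Let $L_j$ be the pullback of a fixed ample symmetric line bundle on $(E^g)^{(p)}$, and let $P_j$ be the image of $P$. Then $\hh_{L_j}(P_j)$ does not depend on $j$.
\end{proof}

\section{Applications}\label{applications}

Let $K$ be as in Theorem \ref{main}, let $A/K$ be traceless of dimension $g$, and let $L$ be an ample symmetric line bundle. The dependence on the polarization in Theorem \ref{main} controls the subgroup generated by an arbitrary point. The result is a function field analog of Bertrand's estimate \cite{Ber} in which the constant does not depend on $A$.

\begin{cor}
Let $P\in A(K)$ have infinite order, let $B\subset A$ be the identity component of the Zariski closure of $\Z P$, and let $b=\dim B$. Then
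\[ \chi(L|_B)\max\{1,\ff(B)\}\le c(p,g,\gamma)\,\hh_L(P)^b. \]
\end{cor}
\begin{proof}
The image of $P$ in $A/B$ has order $n\ll1$, by Corollary \ref{induct}(b) applied to the restriction of scalars of $A/B$. The point $nP$ is non-degenerate in $B$, and Theorem \ref{main} applies to it.
\end{proof}

The same inequality bounds the isogenies through which a point can be lifted. No assumption on separability is needed.

\begin{cor}
Let $P\in A(K)$ be non-degenerate, and let $\psi:A'\to A$ be a $K$-isogeny with $P\in\psi(A'(K))$. Then $\deg\psi\le c(p,g,\gamma)\,\hh_L(P)^g/\chi(L)$.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to a rational preimage of $P$ and to $\psi^*L$, noting that $\chi(\psi^*L)=\deg\psi\cdot\chi(L)$.
\end{proof}

\end{document}
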